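\documentclass[11pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\title{Asymptotics and compactness of holomorphic curves\\ for real-analytic contact forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\providecommand{\abs}[1]{\lvert #1\rvert}
\providecommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Orb}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\tv}{\tilde{v}}
\newtheoremstyle{break}{12pt}{14pt}{\itshape}{}{\bfseries}{}{\newline}%
  {\thmname{#1}\thmnumber{ #2}\thmnote{ \normalfont{(#3)}}}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{break}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
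We show that for a real-analytic contact form every end of a finite energy holomorphic curve converges to a single Reeb orbit, and that sequences of curves break along matching orbits. This removes, for analytic forms, the Morse--Bott hypothesis from the theorems of Hofer--Wysocki--Zehnder, Bourgeois, and Bourgeois--Eliashberg--Hofer--Wysocki--Zehnder. We also determine the limits when the form varies in an analytic family.
\end{abstract}

\section{Introduction}

Let $Y$ be a closed manifold with a contact form $\alpha$. Denote by $R$ the Reeb field and by $\Pi$ the projection onto $\xi=\ker\alpha$ along $R$. A smooth complex structure $J$ on $\xi$ is \emph{compatible} if $d\alpha(\cdot,J\cdot)$ is a metric on $\xi$. It extends to the symplectization $\RR\times Y$ by $J\partial_a=R$. A map $\tu=(a,u)$ from a Riemann surface to $\RR\times Y$ is \emph{$J$-holomorphic} if, in conformal coordinates $(s,t)$,
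\begin{equation}\label{eq.CR}
\Pi u_t=J\Pi u_s,\qquad a_s=\alpha(u_t),\qquad a_t=-\alpha(u_s).
\end{equation}
Its \emph{energy} is the supremum of $\int\tu^*d(\varphi(a)\alpha)$ over all smooth nondecreasing $\varphi:\RR\to[0,1]$. Curves of finite energy were introduced by Hofer \cite{Hof93} and are the basic objects of symplectic field theory. They detect the closed Reeb orbits, that is, the elements with $T\neq0$ of the sets
\[
\Orb_T=\{\gamma:S^1\to Y\mid\dot\gamma=TR(\gamma)\},\qquad S^1=\RR/\mathbb{Z},\quad T\in\RR.
\]

Hofer showed that an unbounded end of finite energy approaches a closed orbit along a sequence of circles. Convergence of the whole end is due to Hofer--Wysocki--Zehnder \cite{HWZ1} for nondegenerate forms, and to the same authors \cite{HWZ4} and Bourgeois \cite{Bou02} for Morse--Bott forms. The compactness theorem of symplectic field theory \cite{BEHWZ,CM05} makes the same assumptions. It needs them to show that the two ends of a long cylinder of small area are close to the same orbit, cf.\ \cite{HWZ02}. Some hypothesis is necessary, since Siefring \cite{Sie17} constructed smooth contact forms with finite energy ends whose limit set is a torus of orbits.

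For a given flow the Morse--Bott condition is hard to verify, and it typically fails at bifurcations. On the other hand, many flows of interest are real-analytic, such as geodesic flows of analytic metrics and Reeb flows on analytic star-shaped hypersurfaces. We prove that analyticity of $\alpha$ suffices, however degenerate the orbits are. The complex structure only has to be smooth. To take differences of maps, we fix an embedding of $Y$ in a Euclidean space.

\begin{thm}[Uniqueness of the asymptotic orbit]\label{thm.ends}
Let $\alpha$ be real-analytic, and let $\tu:[0,\infty)\times S^1\to\RR\times Y$ be $J$-holomorphic with finite energy. Then there are $T,a_0\in\RR$, $\gamma\in\Orb_T$ and $\kappa>0$ such that, with $\tu_\infty(s,t)=(Ts+a_0,\gamma(t))$,
\[
\norm{\tu-\tu_\infty}_{C^j([s,s+1]\times S^1)}\leq C_j\,s^{-\kappa}\qquad\text{for all } j\geq0,\ s\geq1.
\]
\end{thm}

In the next theorem the contact form may vary. An \emph{analytic family} consists of contact forms $\alpha_c$, for $c$ near $0\in\RR^q$, that are jointly real-analytic in $c$ and the point of $Y$, with $\alpha_0=\alpha$. The family may be constant.

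\begin{thm}[Compactness]\label{thm.compact}
Let $\alpha_k=\alpha_{c_k}$ belong to an analytic family, with $c_k\to0$, and let $J_k\to J$ smoothly, with $J_k$ compatible with $\alpha_k$. Let $\tu_k=(a_k,u_k):\Sigma_k\setminus\Gamma_k\to\RR\times Y$ be $J_k$-holomorphic, where $\Sigma_k$ is a closed connected Riemann surface. Assume that the genus, the cardinality of $\Gamma_k$ and the energy are bounded.

Then, after passing to a subsequence and adding boundedly many points to $\Gamma_k$, one can cut $\Sigma_k\setminus\Gamma_k$ along circles into a fixed finite collection of \emph{bodies} and \emph{necks} as follows.
\begin{enumerate}
\item[(i)] To each body belongs a finite energy $J$-holomorphic curve $\tv$ on a punctured surface. As $k\to\infty$ the body exhausts this surface, and the complex structures converge. After translations in $\RR$, the $C^j$-distance between $\tu_k$ and $\tv$ on the whole body tends to zero for every $j$, in a metric that is cylindrical near the punctures.
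\item[(ii)] Each neck is conformally $I_k\times S^1$, where $I_k$ is a compact interval or a half-line. On it $\int u_k^*d\alpha_k\to0$, and $\partial_sa_k$ converges uniformly to a constant $T$. After reparametrization, the paths $s\mapsto u_k(s,\cdot)$ converge uniformly to a Lipschitz path in $\Orb_T$. Up to rotation of $S^1$, each endpoint of this path is the asymptotic orbit of the adjacent curve $\tv$ or, at a puncture, the limit of the asymptotic orbits of $\tu_k$.
\item[(iii)] If $\alpha_k=\alpha$ for all $k$, then all these paths are constant. In any case, the image under $\tu_k$ of a neck with $T=0$ has diameter tending to zero.
\end{enumerate}
\end{thm}

For a fixed form, adjacent limit curves therefore share their asymptotic orbit or meet in a node. This is the matching condition for a holomorphic building in \cite{BEHWZ}; we do not repeat the bookkeeping that sorts the curves into levels. For varying forms, the paths in (ii) play the role of the gradient lines in Bourgeois's description \cite{Bou02} of perturbations of a Morse--Bott form. Here neither $\alpha$ nor the perturbation is subject to any transversality condition.

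\begin{rem}
The following construction, cf.\ \cite{Bou02,Sie17}, shows that both statements are sharp. Let $\lambda$ be the standard form on $S^3$, with Hopf fibres of period one, and lift $J$ from $S^2$. For a function $f$ on $S^2$ put $\alpha=e^f\lambda$. Then $R=e^{-f}(R_\lambda+X)$, where $X$ is horizontal and $JX$ is the lift of $\nabla f$. Given a gradient line $z'=\nabla f(z)$, let $u(s,t)$ be its horizontal lift moved for time $t$ along the fibres, and let $a'(s)=e^{f(z(s))}$. This solves \eqref{eq.CR} and has finite energy. For $f=-(1-x_3)^m$ with $m\geq2$, the rate of convergence is $s^{-1/(2m-2)}$, so $\kappa$ can be arbitrarily small. For the forms $e^{f/k}\lambda$, one obtains nonconstant paths in (ii).
\end{rem}

Both proofs rest on an inequality for the action $\A(\gamma)=\int_{S^1}\gamma^*\alpha$, which takes the place of the spectral gap used in the Morse--Bott case.

\begin{thm}[{\L}ojasiewicz inequality for the action]\label{thm.Loj}
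Let $\alpha$ be real-analytic and $T\in\RR$. There are a $C^1$-neighborhood $\U$ of $\Orb_T$ in the space of loops, $\theta\in(0,\frac12]$ and $C<\infty$ such that
\begin{equation}\label{eq.Loj}
\abs{\A(\gamma)-T}^{1-\theta}\leq C\norm{\Pi\dot\gamma}_{L^2}\qquad\text{for all }\gamma\in\U.
\end{equation}
\end{thm}

Deducing convergence from such an inequality is the method of {\L}ojasiewicz \cite{Loj65} and Simon \cite{Sim83}. Morgan--Mrowka--Ruberman \cite{MMR94} applied it to instantons on cylinders. The closest precedent known to us is the work of Solomon--Verbitsky \cite{SV19} on holomorphic curves with boundary on analytic Lagrangians that intersect arbitrarily.

Two further points arise in our setting. First, the action is invariant under reparametrization, so \eqref{eq.Loj} does not control motion in the Reeb direction. We control that motion through the equation for $a$. Second, the constants in \eqref{eq.Loj} need not be uniform in a family. There we use instead a bound on almost critical values, following Kurdyka \cite{Kur98} and D'Acunto--Kurdyka \cite{DK06}. The bubbling analysis follows the scheme of \cite{Hof93,BEHWZ}.

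\section{The {\L}ojasiewicz inequality for the action}

Fix an analytic family $\alpha_c$, with actions $\A_c$, projections $\Pi_c$ and Reeb flows $\Phi_c^r$. Near any orbit, the return map reduces the action to a function of finitely many variables. Let $\dim Y=2n+1$.

\begin{lemma}[Reduction]\label{lem.red}
Let $\gamma_0\in\Orb_T$. There is a real-analytic function $S_c(z)$ of $(c,z)$ near $0\in\RR^q\times\RR^{2n}$, with $S_0(0)=T$, that has the following property. Let $B$ be a small closed ball about $0\in\RR^{2n}$. If $c$ is sufficiently small and $\gamma$ is a loop sufficiently $C^1$-close to $\gamma_0$, then there is $z\in B$ with
\begin{equation}\label{eq.red}
\abs{\A_c(\gamma)-S_c(z)}\leq C\ell^2,\qquad\abs{\nabla S_c(z)}\leq C\ell,\qquad\text{where }\ell=\norm{\Pi_c\dot\gamma}_{L^2}.
\end{equation}
If $T=0$, then $S\equiv0$.
\end{lemma}

\begin{proof}
We drop the index $c$; all constants are uniform for small $c$. Choose an analytic embedding $\iota$ of a ball in $\RR^{2n}$, transverse to $R$, with $\iota(0)=\gamma_0(0)$. Put $\beta=\iota^*\alpha$ and $\Psi(z,r)=\Phi^r(\iota(z))$. Then $\Psi$ is a local diffeomorphism with $\Psi^*\alpha=dr+\beta$.

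The implicit function theorem gives a return time $\tau(z)$ near $T$ and a return map $P(z)$ near $0$, both analytic in $(c,z)$, such that $\Psi(z,\tau(z))=\iota(P(z))$. Pulling back $\alpha$ gives $d\tau+\beta=P^*\beta$. Define
\[
S(z)=\tau(z)+\int_{[P(z),z]}\beta,
\]
where the integral is over the straight segment. This function is analytic. If $T=0$, then $\tau=0$ and $P=\mathrm{id}$, so $S=0$.

The first variation of $\int_{[x,y]}\beta$ is
\[
\beta_y(\dot y)-\beta_x(\dot x)+\int_0^1d\beta\big((1-\sigma)\dot x+\sigma\dot y,\,y-x\big)\,d\sigma.
\]
In $dS$ the two boundary terms cancel against $d\tau$. Hence
\begin{equation}\label{eq.dS}
\abs{\nabla S(z)}\leq C\abs{P(z)-z}.
\end{equation}

A loop $\gamma$ near $\gamma_0$ has a unique lift $\gamma(t)=\Psi(z(t),r(t))$, $0\leq t\leq1$, that is close to $(0,Tt)$. Put $z=z(1)$. Since $\gamma(0)=\gamma(1)$ and $\Psi$ is injective near $(0,0)$, we have $z(0)=P(z)$ and $r(1)-r(0)=\tau(z)$. Therefore
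\[
\A(\gamma)=\tau(z)+\int_0^1\beta(\dot z(t))\,dt.
\]
Moreover $\Pi\dot\gamma=\Pi\,d\Phi^r\,d\iota(\dot z)$, and the maps $\Pi\,d\Phi^r\,d\iota$ are isomorphisms onto $\xi$ with bounded inverses. So the path $z(\cdot)$ has length at most $C\ell$. In particular $\abs{P(z)-z}\leq C\ell$, and \eqref{eq.dS} gives the second estimate in \eqref{eq.red}.

Finally, $\A(\gamma)-S(z)$ is the integral of $\beta$ over a closed curve of length at most $C\ell$. Subtracting a constant one-form from $\beta$ shows that this integral is $O(\ell^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.Loj}]
Since $\Orb_T$ is compact, it is enough to work near one $\gamma_0\in\Orb_T$, where we may assume $\ell\leq1$. The gradient inequality for analytic functions \cite{Loj65} provides $\theta\in(0,\frac12]$ such that $\abs{S_0-T}^{1-\theta}\leq C\abs{\nabla S_0}$ on a small ball $B$. With \eqref{eq.red}, we obtain
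\[
\abs{\A(\gamma)-T}\leq C\ell^{1/(1-\theta)}+C\ell^2\leq C\ell^{1/(1-\theta)}.\qedhere
\]
\end{proof}

By \eqref{eq.Loj}, all orbits near $\Orb_T$ have action $T$. The union of the sets $\Orb_T$ with $\abs T\leq E_0$ is compact, so we recover the well-known fact that
\begin{equation}\label{eq.spec}
\{T\in[-E_0,E_0]\mid\Orb_T\neq\emptyset\}\quad\text{is finite for every }E_0.
\end{equation}

The next lemma replaces \eqref{eq.Loj} in families. We write $\abs V$ for the Lebesgue measure of $V\subset\RR$.

\begin{lemma}[Almost critical values]\label{lem.crit}
Let $S_c(z)$ be analytic near $K\times B$, where $K$ and $B$ are closed balls, and set
\[
V_c(r)=\{S_c(z)\mid z\in B,\ \abs{\nabla S_c(z)}\leq r\}.
\]
There is $N$ such that for all $c\in K$, each $V_c(r)$ has at most $N$ components and $\int_0^\infty\abs{V_c(r)}\,r^{-2}dr\leq N$.
\end{lemma}

\begin{proof}
We use three properties of globally subanalytic sets \cite{DM96}. The fibres of a subanalytic family have boundedly many components. A family of nonempty sets has a subanalytic selection. A subanalytic function of one variable is $C^1$ outside a finite set. The first property gives the bound on the number of components.

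For $v\in S_c(B)$, let $m_c(v)$ be the minimum of $\abs{\nabla S_c}$ on $B\cap\{S_c=v\}$. Select a minimizer $z_c(v)$ that is subanalytic in $(c,v)$. Differentiating $S_c(z_c(v))=v$ gives $1\leq m_c\abs{z_c'}$ outside a finite set. Since $V_c(r)=\{m_c\leq r\}$, Fubini's theorem yields
\[
\int_0^\infty\frac{\abs{V_c(r)}}{r^2}\,dr=\int_{S_c(B)}\frac{dv}{m_c(v)}\leq\int_{S_c(B)}\abs{z_c'(v)}\,dv.
\]
The curve $z_c$ is injective and lies in $B$. Almost every hyperplane meets it in finitely many points, and their number is bounded independently of $c$. The Cauchy--Crofton formula therefore bounds its length.
\end{proof}

\section{Uniqueness and compactness}

Fix an energy bound $E_0$. We use the metric $da^2+\alpha^2+d\alpha(\Pi\cdot,J\Pi\cdot)$, or its analogue for a nearby pair $(\alpha_c,J')$, and write $\abs{d\tu}=\abs{\tu_s}$. By the \emph{area} of a curve we mean $\int u^*d\alpha$, which is at most its energy. Equation \eqref{eq.CR} gives
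\begin{equation}\label{eq.lap}
u^*d\alpha=\abs{\Pi u_s}^2\,ds\wedge dt,\qquad a_{ss}+a_{tt}=\abs{\Pi u_s}^2.
\end{equation}

Two standard facts, which hold for all smooth forms, will be used; see \cite{Hof93}. Bounds on $d\tu$ imply interior bounds on all its derivatives. Moreover, if $\tu_k$ is defined on the disc $D_{\rho_k}$ and $\rho_k\abs{d\tu_k(0)}\to\infty$, then Hofer's rescaling lemma gives affine embeddings $\psi_k:D_{\rho_k'}\to D_{\rho_k}$ with
\begin{equation}\label{eq.rescale}
\rho_k'\to\infty,\qquad\abs{d(\tu_k\circ\psi_k)}\leq2,\qquad\abs{d(\tu_k\circ\psi_k)(0)}=1.
\end{equation}
The following consequences are also well known.

\begin{lemma}[Curves of small area]\label{lem.small}
Consider curves of energy at most $E_0$.
\begin{enumerate}
\item[(a)] There are $\hbar>0$ and $\rho_0\geq2$ such that, for all pairs near $(\alpha,J)$, every curve on $D_{\rho_0}$ with $\abs{d\tu(0)}\geq1$ has area greater than $\hbar$.
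\item[(b)] Let $\tu_k$ be curves on $[-L_k,L_k]\times S^1$, with $L_k\to\infty$, for pairs converging to $(\alpha,J)$. If their areas on compact sets tend to zero, then after translations a subsequence converges in $C^\infty_{\mathrm{loc}}$ to $(Ts,\gamma(t))$, where $\gamma\in\Orb_T$ and $\abs T\leq E_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (a) fails, then \eqref{eq.rescale} produces a nonconstant plane with finite energy, bounded gradient and zero area. By \eqref{eq.lap} and Liouville's theorem, $a$ is affine, and it is nonconstant by \eqref{eq.CR}. Then $\int\varphi'(a)\abs{\nabla a}^2=\infty$ for nonconstant $\varphi$, contradicting finite energy.

In (b), part (a) gives a gradient bound, so we obtain a limit with bounded gradient and zero area. Again $a$ is affine, and periodicity gives $a=Ts$ after a translation. Now \eqref{eq.CR} says that $u_s=0$ and $u_t=TR$. This cylinder has energy $\abs T$.
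\end{proof}

Call a holomorphic cylinder on $I\times S^1$ \emph{$\delta$-thin} if for every $s\in I$ there is $\gamma\in\Orb_T$, with $\abs T\leq E_0$, such that
\[
\norm{u(s,\cdot)-\gamma}_{C^1}+\norm{a_t(s,\cdot)}_{C^0}\leq\delta.
\]
Here $\Orb_T$ always refers to $\alpha$, even if the cylinder is holomorphic for $(\alpha_c,J')$. With $\norm\cdot$ the norm of $L^2(S^1)$, put
\[
A(s)=\A_c(u(s,\cdot)),\qquad\ell(s)=\norm{\Pi_cu_s}=\norm{\Pi_cu_t}.
\]
Stokes' theorem gives $A'=\ell^2$. As $\delta\to0$ and $c\to0$, the difference $A(s)-T$ tends to zero uniformly. So for small $\delta$ and $c$, continuity of $A$ and \eqref{eq.spec} show that $T$ does not depend on $s$. It follows that the area $\E=\int_I\ell^2$ tends to zero as well, whatever the length of $I$.

\begin{lemma}[Length of thin cylinders]\label{lem.neck}
There are $\theta\in(0,\frac12)$ and $C<\infty$ such that the following holds if $\delta$ and $c$ are small and $J'$ is close to $J$. Every $\delta$-thin cylinder over $I=[s_-,s_+]$ satisfies
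\begin{gather}
\norm{a_t(s)}\leq\delta e^{-2\pi(s-s_-)}+\delta e^{-2\pi(s_+-s)}+\tfrac12\int_Ie^{-2\pi\abs{s-\sigma}}\ell(\sigma)\,d\sigma,\label{eq.at}\\
\int_I\norm{u_s}\,ds\leq C\delta+C\int_I\ell\,ds,\label{eq.length}\\
\int_I\ell\,ds\leq C.\label{eq.bounded}
\end{gather}
If $c=0$ or $T=0$, then moreover
\begin{equation}\label{eq.holder}
\int_I\ell\,ds\leq C\E^\theta.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\abs{A-T}\leq1$ and that $\abs{\Pi_cu_s}\leq1$ pointwise. Then $e=\abs{\Pi_cu_s}^2$ satisfies $\norm e\leq\ell\leq1$.

(1) By \eqref{eq.lap}, the Fourier coefficients in $t$ satisfy $a_m''-(2\pi m)^2a_m=e_m$. For $m\neq0$, the Dirichlet Green's function of this equation on $I$ is bounded in absolute value by $e^{-2\pi\abs m\abs{s-\sigma}}/(4\pi\abs m)$. Thus
\[
\abs{a_m(s)}\leq\sum_\pm e^{-2\pi\abs{s-s_\pm}}\abs{a_m(s_\pm)}+\frac1{4\pi\abs m}\int_Ie^{-2\pi\abs{s-\sigma}}\abs{e_m(\sigma)}\,d\sigma.
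\]
Multiplying by $2\pi\abs m$ and taking the $l^2$-norm in $m$ gives \eqref{eq.at}. Since $u_s=\Pi_cu_s-a_tR_c$, integration gives \eqref{eq.length}.

(2) Suppose that $c=0$ or $T=0$, and put $F=A-T$. Then
\begin{equation}\label{eq.F}
\abs F^{1-\theta}\leq C\ell.
\end{equation}
For $c=0$ this is Theorem \ref{thm.Loj}, with constants that are uniform by \eqref{eq.spec}. For $T=0$, Lemma \ref{lem.red} gives the stronger bound $\abs F\leq C\ell^2$. We are free to decrease $\theta$.

The function $G=\operatorname{sign}(F)\abs F^\theta$ is nondecreasing. Where $F\neq0$ we have
\[
G'=\theta\abs F^{\theta-1}\ell^2\geq\theta\ell/C,
\]
while $\ell=0$ almost everywhere on $\{F=0\}$. Since $G(s_+)-G(s_-)\leq2\E^\theta$, this proves \eqref{eq.holder}.

(3) For general $c$, cover $\Orb_T$ by finitely many of the neighborhoods from Lemma \ref{lem.red}. Let $V_c^i(r)$ be the corresponding sets from Lemma \ref{lem.crit}. For $j\geq0$ put
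\[
I_j=\{s\in I\mid2^{-j-1}<\ell(s)\leq2^{-j}\}.
\]
By \eqref{eq.red}, the set $A(I_j)$ lies within distance $C4^{-j}$ of $\bigcup_iV_c^i(C2^{-j})$, and this union has boundedly many components. The function $A$ is nondecreasing with $A'=\ell^2>0$ on $I_j$, so it is injective there. Hence
\[
\int_{I_j}\ell\,ds\leq2^{j+1}\int_{I_j}A'\,ds=2^{j+1}\abs{A(I_j)}\leq2^{j+1}\sum_i\abs{V_c^i(C2^{-j})}+C'2^{-j}.
\]
The sets $V_c^i(r)$ increase with $r$, so $\abs{V^i_c(r)}/r\leq2\int_r^{2r}\abs{V^i_c(\rho)}\rho^{-2}d\rho$. Summing over $j$ and applying Lemma \ref{lem.crit} gives \eqref{eq.bounded}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.ends}]
Let $E_0$ be the energy of $\tu$. The area of $[s,\infty)\times S^1$ tends to zero as $s\to\infty$. By Lemma \ref{lem.small}(b), applied to translates, this half-cylinder is $\delta(s)$-thin with $\delta(s)\to0$, and all derivatives of $d\tu$ are bounded on $[1,\infty)\times S^1$. In particular, $F=A-T$ increases to zero, where $\abs T\leq E_0$.

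By \eqref{eq.F} we have $\abs F'\leq-C^{-1}\abs F^{2-2\theta}$ for large $s$. Therefore $\abs{F(s)}\leq Cs^{-1/(1-2\theta)}$. The area of $[s,\infty)\times S^1$ equals $\abs{F(s)}$, so \eqref{eq.holder} yields
\[
\int_s^\infty\ell\leq Cs^{-\kappa_0},\qquad\kappa_0=\frac{\theta}{1-2\theta}.
\]
Apply \eqref{eq.at} with $s_-=s/2$ and $s_+\to\infty$, and integrate over $[s,\infty)$. This gives
\begin{equation}\label{eq.tail}
\int_s^\infty\big(\norm{a_t}+\norm{u_s}\big)\leq Ce^{-\pi s}+C\int_{s/2}^\infty\ell\leq Cs^{-\kappa_0}.
\end{equation}
Thus $u(s,\cdot)$ converges in $L^2$, at the rate $s^{-\kappa_0}$, to a loop $\gamma$. By thinness, $\gamma\in\Orb_T$.

The mean $\bar a(s)=\int_{S^1}a(s,t)\,dt$ satisfies $\bar a'=T+F$ by \eqref{eq.CR}. So there is $a_0$ with $\abs{\bar a-Ts-a_0}\leq Cs^{-2\kappa_0}$. Also $\norm{a-\bar a}\leq\norm{a_t}$. Together with \eqref{eq.tail}, this shows that
\[
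\norm{\tu-\tu_\infty}_{L^1([s,s+1]\times S^1)}\leq Cs^{-\kappa_0}.
\]
Interpolating with the bounds on higher derivatives proves the theorem for every $\kappa<\kappa_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.compact}]
We pass to subsequences freely. Begin by adding three points to $\Gamma_k$, so that the domains are stable.

(1) \emph{Gradient bounds.} We claim that after adding boundedly many further points,
\begin{equation}\label{eq.grad}
\abs{d(\tu_k\circ\psi)(0)}\leq C\quad\text{for all injective holomorphic }\psi:D_1\to\Sigma_k\setminus\Gamma_k.
\end{equation}
If this fails, there are injective holomorphic maps $\psi_k$ into $\Sigma_k\setminus\Gamma_k$ that satisfy \eqref{eq.rescale}. By Lemma \ref{lem.small}(a), $\tu_k$ has area greater than $\hbar$ on $\psi_k(D_{\rho_0})$. Add $\psi_k(0)$ and $\psi_k(1)$ to $\Gamma_k$, and repeat. The process stops after at most $E_0/\hbar$ rounds, provided that the discs from different rounds are disjoint for large $k$.

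Suppose that $\psi_k(D_{\rho_0})$ meets the disc $\chi_k(D_{\rho_0})$ of a later round, where $\chi_k$ is defined on $D_{r_k}$ and $r_k\to\infty$. The image of $\chi_k$ omits $\psi_k(0)$ and $\psi_k(1)$. Hence every circle $\chi_k(\partial D_r)$ with $\rho_0<r<r_k$ meets $\psi_k(D_{\rho_0})$. Let $L(r)$ be the length of the part of this circle in $\psi_k(D_{2\rho_0})$, measured in the Euclidean coordinate given by $\psi_k$. By the Cauchy--Schwarz inequality,
\[
\int_{\rho_0}^{r_k}\frac{L(r)^2}{2\pi r}\,dr\leq4\pi\rho_0^2.
\]
So we can choose $r$, depending on $k$, with $L(r)\to0$. This circle then lies entirely in $\psi_k(D_{2\rho_0})$, where it encloses a Jordan domain $\Delta_k$ with diameter tending to zero. The other side of the circle contains $\psi_k(0)$ or $\psi_k(1)$, so $\chi_k(D_r)=\Delta_k$. By \eqref{eq.rescale}, the area of $\tu_k$ on $\Delta_k$ tends to zero. But it exceeds $\hbar$, a contradiction. This proves \eqref{eq.grad}.

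(2) \emph{Bodies.} We use Deligne--Mumford compactness in the following form, see \cite{Hum97,BEHWZ}. Along a subsequence, $\Sigma_k\setminus\Gamma_k$ is the union of a fixed compact surface with boundary, on which the complex structures converge smoothly, and finitely many conformal cylinders. These are either half-infinite or of length tending to infinity, and the gluing maps converge smoothly. Attaching a half-cylinder to each boundary circle of the compact surface gives finitely many punctured surfaces.

By \eqref{eq.grad}, the gradients are bounded on the compact surface and in the flat coordinates of the cylinders. After translations, $\tu_k$ therefore converges in $C^\infty_{\mathrm{loc}}$ on each punctured surface to a curve of energy at most $E_0$.

Next look for a sequence of \emph{centers} $s_k$ in one of the cylinders, with diverging distance from the boundary circles, such that the maps $\tu_k(s_k+\cdot,\cdot)$ converge after translations to a cylinder of positive area. Repeat this, requiring each new sequence to have diverging distance from the earlier ones as well. By Theorem \ref{thm.ends} and Stokes' theorem, the area of such a limit is a difference of two numbers from the finite set \eqref{eq.spec}. These areas are thus bounded below, and after finitely many steps no subsequence admits a further center.

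Choose $L_k\to\infty$ slowly. The bodies are the components of the compact surface, extended by length $L_k$ into the adjacent cylinders, and the regions $[s_k-L_k,s_k+L_k]\times S^1$ around the centers. If $L_k$ grows slowly enough, then the bodies are disjoint and (i) holds.

(3) \emph{Necks.} The remaining pieces are the necks. Any sequence of circles in a neck has diverging distance from all centers and boundary circles. Since there is no further center, the area on bounded regions around these circles tends to zero. By Lemma \ref{lem.small}(b), each neck is therefore $\delta_k$-thin with $\delta_k\to0$, and we may assume that its constant $T$ is independent of $k$. It follows that its area $\E_k$ tends to zero, and that $\partial_sa_k=\alpha_k(\partial_tu_k)\to T$ uniformly.

By \eqref{eq.length} and \eqref{eq.bounded}, the paths $s\mapsto u_k(s,\cdot)$ have uniformly bounded length in $L^2$. On a half-line, we close up the path with the asymptotic orbit given by Theorem \ref{thm.ends} for $\alpha_k$. We can then reparametrize the paths over $[0,1]$ to be uniformly Lipschitz in $L^2$. The loops are bounded in $C^1$ and are $\delta_k$-close to $\Orb_T$. By the Arzel\`a--Ascoli theorem, a subsequence of the paths converges uniformly to a Lipschitz path in $\Orb_T$. Its endpoints are as stated, by (i) and Theorem \ref{thm.ends}. This proves (ii).

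If $\alpha_k=\alpha$ or $T=0$, then \eqref{eq.length} and \eqref{eq.holder} bound the length of the path by $C(\delta_k+\E_k^\theta)$. This tends to zero, so the limit path is constant. Finally, if $T=0$, then $\abs{\bar a_k'}=\abs A\leq C\ell^2$ by Lemma \ref{lem.red}. The oscillation of $a_k$ on the neck is thus at most $C\E_k+2\delta_k$, which completes the proof of (iii).
\end{proof}

\end{document}
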